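\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Nov}{\mathcal N}
\newcommand{\bF}{\mathbf F}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\fF}{\mathfrak F}
\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\title{On the finitely generated subgroups of free pro-$p$ groups}
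\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely generated subgroup of an ultraproduct of free pro-$p$ groups is finitely presented. It follows that free pro-$p$ groups, viewed as abstract groups, are coherent and equationally Noetherian: every system of equations with finitely many variables and finitely many coefficients is equivalent to a finite subsystem. If such a subgroup contains no $\Z^2$, then it is hyperbolic, virtually free-by-cyclic and virtually compact special. In particular, finitely generated parafree groups are finitely presented, hyperbolic and linear. The main tool is a criterion for a RFRS group to be finitely presented, which we prove using the two Novikov rings of a map to $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

The theory of equations over free groups rests on two finiteness theorems. The first says that free groups are \emph{equationally Noetherian}: every system of equations in finitely many variables has the same solutions as one of its finite subsystems \cite{Gub86,BMR99}. The second, due to Kharlampovich--Myasnikov and Sela, says that limit groups are finitely presented \cite{KM98,Sel01}. There have been several steps towards a similar theory over free pro-$p$ groups \cite{KZ11,CKR16}, but the usual tools are missing. The first theorem comes from linearity, and a nonabelian free pro-$p$ group is not a closed subgroup of $\mathrm{GL}_n$ over any local field \cite{BL99}. The second comes from splittings over abelian subgroups, for which there is no evident source in the pro-$p$ setting.

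Free pro-$p$ groups also have many more finitely generated subgroups than free groups do. They contain all limit groups \cite{BG10}, and finitely generated subgroups of free $\Q$-groups embed in them for almost all $p$ \cite{Jai24}. They also contain Baumslag's finitely generated \emph{parafree} groups, that is, the finitely generated residually nilpotent groups with the same lower central quotients as a free group \cite{Bau67,Bau69}. To our knowledge, all three parts of the following question have been open. The last goes back to Baumslag's work (see \cite{Bau05} for a survey).

\begin{q}\label{q:main}
Let $\bF$ be a free pro-$p$ group, regarded as an abstract group.
\begin{enumerate}
\item Is $\bF$ equationally Noetherian?
\item Is $\bF$ coherent? That is, are its finitely generated subgroups finitely presented?
\item Is every finitely generated parafree group finitely presented? Is it hyperbolic? Is it linear?
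\end{enumerate}
\end{q}

We treat these questions together. Let $\fF$ be the class of all free pro-$p$ groups, for all primes $p$. Take a finitely generated free group $F$, a sequence of homomorphisms $\varphi_n\colon F\to\bF_n$ with $\bF_n\in\fF$, and a nonprincipal ultrafilter $\omega$ on $\N$. Put
\[
K_\infty=\{w\in F:\varphi_n(w)=1\text{ for $\omega$-almost all }n\}.
\]
We call $F/K_\infty$ an \emph{$\fF$-limit group}. These are the finitely generated subgroups of ultraproducts of members of $\fF$, and constant sequences give the finitely generated subgroups of free pro-$p$ groups. Our main result says that they are all finitely presented and residually finite rationally solvable (RFRS).

\begin{mainthm}\label{thm:A}
Every $\fF$-limit group is finitely presented and RFRS. In particular, free pro-$p$ groups are coherent as abstract groups.
\end{mainthm}

Since free groups embed in free pro-$p$ groups, this contains the theorem of Kharlampovich--Myasnikov and Sela, and the proof uses neither $\mathbb R$-trees nor JSJ decompositions. It also answers the first part of Question~\ref{q:main}, uniformly in $p$.

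\begin{maincor}\label{cor:B}
Every subset $S$ of the free group $F(x_1,\dots,x_m)$ has a finite subset $S_0$ such that the systems $S=1$ and $S_0=1$ have the same solutions in $\bF^m$ for every $\bF\in\fF$. Consequently, every system in finitely many variables with coefficients in a finitely generated subgroup of $\bF$ is equivalent over $\bF$ to a finite subsystem.
\end{maincor}

This is the equationally Noetherian property in the sense of \cite{GH19}. Our equations are ordinary words. We make no claim about pro-$p$ words, or about systems whose coefficients generate an infinitely generated group. Analogous results were known for free solvable groups and, more generally, for Romanovskii's rigid solvable groups \cite{Rom09}.

When there are no abelian subgroups of higher rank, we can say much more. In a \emph{free-by-cyclic} group, we allow the free kernel to have infinite rank.

\begin{mainthm}\label{thm:C}
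An $\fF$-limit group with no subgroup isomorphic to $\Z^2$ is virtually free-by-cyclic, hyperbolic, locally quasiconvex and virtually compact special.
\end{mainthm}

\begin{maincor}\label{cor:D}
Every finitely generated parafree group is finitely presented, hyperbolic, linear over $\Z$ and subgroup separable. The isomorphism problem is solvable for finite presentations of parafree groups.
\end{maincor}

Earlier results in this direction assume something about the presentation or the dimension. Morales proved that one-relator parafree groups are hyperbolic and virtually special \cite{Mor22}, and Fisher and Klinge studied parafree groups that are assumed to have cohomological dimension two \cite{FK24}. Likewise, the characterisation of coherent RFRS groups by Fisher, Linton and S\'anchez-Peralta \cite{FLS26} concerns groups of rational cohomological dimension at most two. We assume only finite generation, and the groups in Theorem~\ref{thm:A} have unbounded dimension.

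\subsection{Summary of the proof}

Let $\chi\colon H\to\Z$ be an epimorphism. Fisher observed in \cite{Fis24} that a module coinduced from $\ker\chi$ is the sum of two halves, one for each Novikov ring of $\chi$. He deduced that the cohomological dimension drops on passing to $\ker\chi$ if the top-dimensional Novikov cohomology vanishes. His argument starts from a finite resolution. We use the same decomposition, in the form of the sequence \eqref{eq:halves} below, to produce one: it lets us transfer finite presentability of the augmentation ideal from the Novikov rings to the group algebra.

For this we need control of the finitely generated subgroups of $\ker\chi$. Let $\D_G$ be the Linnell division ring of a locally indicable group $G$, and let $I_G$ be the augmentation ideal of $\Q[G]$. We call $G$ \emph{$2$-independent} if $a-1$ and $b-1$ are linearly independent in $\D_G\otimes_{\Q[G]}I_G$ whenever $a,b\in G$ do not commute. This is a variant of the $L^2$-independence of Antol\'in and Jaikin-Zapirain \cite{AJ22}.

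\begin{mainthm}\label{thm:E}
Let $G$ be a nontrivial finitely generated RFRS group that is $2$-independent. Then $G$ is finitely presented. Moreover, there are a finite-index subgroup $H\leqslant G$ and an epimorphism $\chi\colon H\to\Z$ such that every finitely generated subgroup of $\ker\chi$ is a free product of free abelian groups. If $G$ contains no $\Z^2$, then $\ker\chi$ is free.
\end{mainthm}

An $\fF$-limit group is not obviously residually finite, so Theorem~\ref{thm:E} does not apply to it directly. We filter it using the derived series of the groups $\bF_n$. As in the work of Cochran--Harvey \cite{CH05} and Romanovskii \cite{Rom09}, the layers are torsion-free modules, and we show that this carries the RFRS property from one level to the next. The levels are indexed by an ultrapower of $\N$, which is not well-ordered. Theorem~\ref{thm:E} is what allows an induction nonetheless: wherever the induction might stall, the quotient is finitely presented, and its shallowest relator gives the next level.

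\section{Preliminaries}

Modules are left modules unless we say otherwise, and $F$ is always the free group on $x_1,\dots,x_m$.

\subsection{Ranks and division rings}

For a finite matrix $A$ over $\Q[G]$, we write $\rk_G(A)$ for its von Neumann rank \cite{Luc02}. If $G$ is finite, this is the $\Q$-dimension of the submodule generated by the rows, divided by $|G|$. If $G$ is a quotient of $F$ and $A$ has entries in $\Z[F]$, then $\rk_G(A)$ denotes the rank of the image of $A$.

The quotients of $F$ form the space of marked groups, in which $F/K_n\to F/K$ means that each word lies in $K_n$ eventually if it lies in $K$, and eventually does not otherwise. We use the following form of L\"uck approximation. It applies to all limits of residually finite groups, since these are sofic.

\begin{thm}[\cite{Luc94,ES05}; see also \cite{Jai19}]\label{thm:approx}
For a matrix $A$ over $\Z[F]$, the function $G\mapsto\rk_G(A)$ is continuous on the space of sofic quotients of $F$.
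\end{thm}

Suppose that $G$ is locally indicable. By \cite{JL20}, the division closure $\D_G$ of $\Q[G]$ in the algebra of affiliated operators is a Hughes-free division ring, and $\rk_G$ is the rank over $\D_G$. We need the following standard properties.
\begin{enumerate}
\item If $H\leqslant G$, then $\D_H\subseteq\D_G$. If the index is finite, then a transversal is a basis of $\D_G$ over $\D_H$.
\item If $G=N\rtimes\langle t\rangle$ with $t$ of infinite order, then $\D_G$ is the Ore localisation of the skew Laurent polynomial ring $\D_N[t^{\pm1}]$. It therefore embeds in each of the skew Laurent series division rings $\D_N((t))$ and $\D_N((t^{-1}))$.
\item If $G$ is solvable, then $\D_G$ is the Ore localisation of $\Z[G]$.
\item If $G\neq1$, then $\D_G\otimes_{\Q[G]}I_G$ has dimension $b_1^{(2)}(G)+1$.
\end{enumerate}

\subsection{RFRS}

Following Agol \cite{Ago08}, we call $G$ \emph{RFRS} if it has a chain of finite-index normal subgroups $G=H_0\geqslant H_1\geqslant\cdots$, with trivial intersection, such that $H_{i+1}$ contains the kernel of $H_i\to\HH_1(H_i;\Q)$ for every $i$. RFRS groups are locally indicable, and their subgroups are RFRS.

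\begin{lem}\label{lem:residual}
A countable residually RFRS group $G$ is RFRS.
\end{lem}

\begin{proof}
Choose homomorphisms $\psi_0,\psi_1,\dots$ from $G$ to RFRS groups such that the kernels have trivial intersection. Let $(H_{l,i})_i$ be a chain as above in the target of $\psi_l$. Then $H_i=\bigcap_{l\leqslant i}\psi_l^{-1}(H_{l,i-l})$ defines such a chain in $G$.
\end{proof}

\begin{lem}\label{lem:upper}
Let $G$ be a finitely generated RFRS group and let $H\trianglelefteq G$ have finite index. Then $\rk_{G/H}(A)\leqslant\rk_G(A)$ for every matrix $A$ over $\Q[G]$.
\end{lem}

\begin{proof}
By \cite[Corollary 1.3 and Proposition 4.4]{Jai21}, $\D_H$ is the universal division ring of fractions of $\Q[H]$. In particular, the rank of a matrix over $\D_H$ is at least the rank of its image under the augmentation $\Q[H]\to\Q$. Apply this to $A$, regarded as a larger matrix over $\Q[H]$. The two ranks are $[G:H]\rk_G(A)$ and $[G:H]\rk_{G/H}(A)$.
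\end{proof}

\subsection{Finiteness properties}

We write $X^\Omega$ for the direct product of copies of $X$ indexed by a set $\Omega$. A finitely generated module $I$ over a ring $S$ is finitely presented if and only if the natural map $S^\Omega\otimes_SI\to I^\Omega$ is injective for all $\Omega$, in which case it is an isomorphism. Homology of a group of type $\mathrm{FP}_\infty$ commutes with direct products of coefficient modules. See \cite{BE74} for both facts.

A finitely generated group $H$ is of type $\mathrm{FP}_2(\Q)$ if and only if $I_H$ is finitely presented. Such groups split along maps to $\Z$.

\begin{thm}[{\cite[Theorem A]{BS78}}]\label{thm:BS}
If $H$ is of type $\mathrm{FP}_2(\Q)$ and $\chi\colon H\to\Z$ is an epimorphism, then $H$ is an HNN extension whose base group and associated subgroups are finitely generated subgroups of $\ker\chi$.
\end{thm}

\subsection{Independence}

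For $w\in F$, let $\partial w\in\Z[F]^m$ be the row of Fox derivatives of $w$. For a finite list $T$ of words, let $\partial T$ be the matrix with rows $\partial w$, for $w\in T$.

\begin{defn}
Let $K'\leqslant K$ be normal subgroups of $F$, and put $G=F/K$. Words $u_1,\dots,u_s$ are \emph{independent over $G$ modulo $K'$} if
\[
\rk_G\partial(T,u_1,\dots,u_s)=\rk_G\partial T+s
\]
for every finite list $T$ of elements of $K'$.
\end{defn}

Put $M=F/K'$ and suppose that $G$ is locally indicable. By Fox calculus, $\D_G\otimes_{\Q[M]}I_M$ is the quotient of $\D_G^m$ by the span of $\partial K'$, and $w-1$ corresponds to $\partial w$. So the definition says that $u_1-1,\dots,u_s-1$ are linearly independent in this space. The advantage of the formulation by ranks is that it passes to limits.

Note that subgroups of $2$-independent groups are $2$-independent, since for $H\leqslant G$ the natural map $\D_H\otimes_{\Q[H]}I_H\to\D_G\otimes_{\Q[G]}I_G$ is $\D_H$-linear.

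\subsection{Free pro-$p$ groups}

Closed subgroups of free pro-$p$ groups are free pro-$p$. Passing to the closure of the image of $F$, we may therefore assume that our free pro-$p$ groups have finite rank. Let $\bF$ have rank $r$. We write $\bF^{(k)}$ for the terms of its closed derived series, and put $\bS_k=\bF/\bF^{(k)}$. The groups $\bF^{(k)}$ have trivial intersection, and each $\bF^{(k)}/\bF^{(k+1)}$ is a direct product of copies of $\Z_p$.

The pro-$p$ Magnus embedding \cite{Rem79} is a continuous injection
\[
\bS_{k+1}\hookrightarrow\Z_p[[\bS_k]]^r\rtimes\bS_k
\]
whose second coordinate is the quotient map. Its first coordinate is a derivation $d_k\colon\bS_{k+1}\to\Z_p[[\bS_k]]^r$, which embeds $\bF^{(k)}/\bF^{(k+1)}$ as a $\Z_p[\bS_k]$-submodule.

\begin{lem}\label{lem:domain}
The ring $\Z_p[[\bS_k]]$ has no zero divisors. Hence $\Z_p[[\bS_k]]^r$ and $\bF^{(k)}/\bF^{(k+1)}$ are torsion-free $\Z_p[\bS_k]$-modules.
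\end{lem}

\begin{proof}
The completed group algebra over $\Z_p$ of a torsion-free $p$-adic analytic pro-$p$ group has no zero divisors \cite{Neu88}. So it is enough to show that $\bS_k$ is a directed inverse limit of quotients of this kind. Suppose that this holds for $k$. Then $\Z_p[[\bS_k]]^r\rtimes\bS_k$ is the inverse limit of the groups $\Z_p[\Phi]^r\rtimes\bS'$, where $\bS'$ is a torsion-free analytic quotient of $\bS_k$ and $\Phi$ is a finite quotient of $\bS'$. These groups are torsion-free and analytic, and so are their closed subgroups. As $\bS_{k+1}$ is the inverse limit of its images in them, the claim follows by induction.
\end{proof}

\section{Proof of the main result}

\begin{defn}[The Novikov rings]
Let $\chi\colon H\to\Z$ be an epimorphism with kernel $N$, and let $\chi(t)=1$. Let $\mathcal C$ be the $\Q[H]$-bimodule of all formal series $\sum_{i\in\Z}c_it^i$ with $c_i\in\Q[N]$. The \emph{Novikov rings} of $\chi$ are the rings
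\[
\Nov^+=\Q[N]((t))\quad\text{and}\quad\Nov^-=\Q[N]((t^{-1}))
\]
of series that vanish for all sufficiently small $i$, respectively all sufficiently large $i$.
\end{defn}

Cutting a series into two halves, as in the proof of \cite[Theorem 3.5]{Fis24}, gives an exact sequence of $\Q[H]$-bimodules
\begin{equation}\label{eq:halves}
0\longrightarrow\Q[H]\longrightarrow\Nov^+\oplus\Nov^-\longrightarrow\mathcal C\longrightarrow0.\tag{$\dagger$}
\end{equation}
If $H$ is locally indicable, then $\Nov^\pm$ and $\D_H$ both lie in the division ring $\E^\pm=\D_N((t^{\pm1}))$. We quote two results about these rings.

\begin{thm}[Kielak, Fisher]\label{thm:KF}\leavevmode
\begin{enumerate}
\item Let $G$ be a nontrivial finitely generated RFRS group, and let $B$ be a square matrix over $\Q[G]$ that is invertible over $\D_G$. Then there are a finite-index subgroup $H\leqslant G$ and an epimorphism $\chi\colon H\to\Z$ such that $B$, regarded as a matrix over $\Q[H]$, is invertible over both $\Nov^+$ and $\Nov^-$.
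\item Suppose that $\Q$ has a resolution of length $2$ by finitely generated projective $\Q[H]$-modules. If $\chi\colon H\to\Z$ is an epimorphism with $\HH^2(H;\Nov^\pm)=0$, then $\cd_\Q(\ker\chi)\leqslant1$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 5.2]{Kie20}, or \cite[Proposition 3.2]{Fis24}, applied to the two-term complex given by $B$. These results give a one-sided inverse for a nonempty symmetric open set of characters. Such a set contains a multiple of an epimorphism to $\Z$, and the inverse is two-sided because $\Nov^\pm\subseteq\E^\pm$. Part (2) is \cite[Theorem 3.5]{Fis24}.

Our first step needs no finiteness assumption beyond finite generation.

\begin{prop}\label{prop:projective}
Let $G$ be a nontrivial finitely generated RFRS group. There are a finite-index subgroup $H\leqslant G$ and an epimorphism $\chi\colon H\to\Z$ such that
\[
P^\pm=\Nov^\pm\otimes_{\Q[H]}I_H
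\]
is a finitely generated projective $\Nov^\pm$-module, for both signs.
\end{prop}

\begin{proof}
Write $I_G=\Q[G]^m/R$. Choose $r$ elements of $R$ that form a basis of the $\D_G$-span of $R$ in $\D_G^m$. After reordering the coordinates, they are the rows of a matrix $(A\mid B)$, where $B$ is square and invertible over $\D_G$. Choose $H$ and $\chi$ by Theorem~\ref{thm:KF}(1), and put $e=[G:H]$.

We now restrict scalars to $\Q[H]$. Then $I_G=\Q[H]^{em}/R$, and $(A\mid B)$ becomes an $er\times em$ matrix whose rows lie in $R$ and span $\D_HR$ over $\D_H$. Fix a sign, and omit it from the notation. The map
\[
\pi\colon\Nov^{e(m-r)}\oplus\Nov^{er}\longrightarrow\Nov^{e(m-r)},\qquad(u,v)\longmapsto u-vB^{-1}A,
\]
is surjective, and its kernel is the $\Nov$-span of the rows of $(A\mid B)$. Every $\rho\in R$ is a $\D_H$-linear combination of these rows, so computing in $\E$ gives $\pi(\rho)=0$. Hence $\ker\pi=\Nov R$, and $\Nov\otimes_{\Q[H]}I_G$ is free of finite rank.

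Finally, $I_G=I_H\oplus\bigoplus_g\Q[H](g-1)$, where $g$ runs over representatives of the nontrivial right cosets of $H$. So $P$ is a direct summand of this free module.
\end{proof}

\begin{lem}\label{lem:kernel}
In Proposition~\ref{prop:projective}, suppose that $G$ is $2$-independent. Then every finitely generated subgroup of $N=\ker\chi$ is a free product of finitely many free abelian groups of finite rank.
\end{lem}

\begin{proof}
The group $N$ is torsion-free. By the theorems of Grushko and Stallings, it suffices to show that every finitely generated one-ended subgroup $L\leqslant N$ is abelian.

As a $\Q[L]$-module,
\[
\Nov^+=\bigoplus_{i<0}\Q[N]t^i\ \oplus\ \prod_{i\geqslant0}\Q[N]t^i,
\]
and each $\Q[N]t^i$ is free. The functor $\HH^1(L;-)$ commutes with products, and it commutes with direct sums because $L$ is finitely generated. Since $\HH^1(L;\Q[L])=0$, we get $\HH^1(L;\Nov^+)=0$. Thus every derivation $H\to\Nov^+$ is inner on $L$.

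Derivations $H\to\E^+$ are the same as elements of
\[
\Hom_{\Q[H]}(I_H,\E^+)=\Hom_{\Nov^+}(P^+,\E^+)=\Hom_{\Nov^+}(P^+,\Nov^+)\otimes_{\Nov^+}\E^+,
\]
where the last equality holds because $P^+$ is finitely generated and projective. So they are right $\E^+$-linear combinations of derivations $H\to\Nov^+$, and they too are inner on $L$.

Suppose that $a,b\in L$ do not commute. As $H$ is $2$-independent, there is a derivation $d\colon H\to\D_H\subseteq\E^+$ with $d(a)=0$ and $d(b)=1$. By the above, there is $v\in\E^+$ with $d(g)=(g-1)v$ for all $g\in L$. Then $(a-1)v=0$ forces $v=0$, which contradicts $d(b)=1$.
\end{proof}

The next proposition is where we use the two halves.

\begin{prop}\label{prop:FP2}
Let $H$ be finitely generated and let $\chi\colon H\to\Z$ be an epimorphism with kernel $N$. Suppose that every finitely generated subgroup of $N$ is of type $\mathrm{FP}_\infty$, and that $P^\pm=\Nov^\pm\otimes_{\Q[H]}I_H$ is finitely presented over $\Nov^\pm$ for both signs. Then $H$ is of type $\mathrm{FP}_2(\Q)$, and $\HH_2(H;\Nov^\pm)=0$.
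\end{prop}

\begin{proof}
Consider the right $\Q[N]$-modules $X$ such that $\HH_i(L;X)=0$ for all $i\geqslant1$ and all finitely generated $L\leqslant N$. This class contains $\Q[N]$. It is closed under direct sums, and it is closed under direct products because each $L$ is of type $\mathrm{FP}_\infty$. So it contains $\Nov^\pm$ and $\mathcal C^\Omega$ for every set $\Omega$.

Let $X$ be a right $\Q[H]$-module in this class. Taking the direct limit over $L$ gives $\HH_i(N;X)=0$ for $i\geqslant1$. The exact sequence $\HH_2(N;X)\to\HH_2(H;X)\to\HH_1(N;X)$ then gives
\[
\Tor_1^{\Q[H]}(X,I_H)=\HH_2(H;X)=0.
\]
With $X=\Nov^\pm$, this is the second assertion.

For the first, take the product of copies of \eqref{eq:halves} indexed by $\Omega$, and tensor with $I_H$ over $\Q[H]$. Since $\Tor_1^{\Q[H]}(\mathcal C^\Omega,I_H)=0$, the map
\[
\Q[H]^\Omega\otimes I_H\longrightarrow\big((\Nov^+)^\Omega\otimes I_H\big)\oplus\big((\Nov^-)^\Omega\otimes I_H\big)
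\]
is injective. As $P^\pm$ is finitely presented, we have
\[
(\Nov^\pm)^\Omega\otimes_{\Q[H]}I_H=(\Nov^\pm)^\Omega\otimes_{\Nov^\pm}P^\pm\cong(P^\pm)^\Omega.
\]
Under this identification, the injection factors through the natural map $\Q[H]^\Omega\otimes I_H\to I_H^\Omega$. That map is therefore injective for every $\Omega$, and so $I_H$ is finitely presented.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Take $H$ and $\chi$ from Proposition~\ref{prop:projective}. Lemma~\ref{lem:kernel} describes the finitely generated subgroups of $N=\ker\chi$. In particular, they have finite classifying spaces. By Proposition~\ref{prop:FP2} and Theorem~\ref{thm:BS}, $H$ is an HNN extension whose base group and associated subgroups are of this kind. Hence $H$ is finitely presented, and so is $G$.

Now suppose that $G$ contains no $\Z^2$. Then the base group and the associated subgroups are free, so $H$ has a finite two-dimensional classifying space. This gives an exact sequence
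\[
0\longrightarrow C_2\longrightarrow C_1\longrightarrow I_H\longrightarrow0
\]
with $C_1$ and $C_2$ finitely generated and free. It stays exact after tensoring with $\Nov^\pm$, because $\HH_2(H;\Nov^\pm)=0$. It then splits, because $P^\pm$ is projective. Thus $\Hom_{\Q[H]}(C_1,\Nov^\pm)\to\Hom_{\Q[H]}(C_2,\Nov^\pm)$ is surjective, which means that $\HH^2(H;\Nov^\pm)=0$. By Theorem~\ref{thm:KF}(2), $\cd_\Q(N)\leqslant1$. A torsion-free group with this property is free \cite{Dun79}.
\end{proof}

We turn to free pro-$p$ groups. The next lemma shows that their solvable quotients already have the independence that we need.

\begin{lem}\label{lem:solvable}
Let $\varphi\colon F\to\bF$ be a homomorphism to a free pro-$p$ group, and put $R_k=\varphi^{-1}(\bF^{(k)})$ for $k\geqslant0$.
\begin{enumerate}
\item Every $w\in R_k\smallsetminus R_{k+1}$ is independent over $F/R_k$ modulo $R_{k+1}$.
\item If $[a,b]\notin R_{k+1}$, then $a,b$ are independent over $F/R_k$ modulo $R_{k+1}$.
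\end{enumerate}
\end{lem}

\begin{proof}
Put $G=F/R_k\leqslant\bS_k$ and $M=F/R_{k+1}\leqslant\bS_{k+1}$. The group $G$ has a finite normal series with torsion-free abelian factors. So it is locally indicable, and $\D_G$ is the Ore localisation of $\Z[G]$. Put $V=\D_G\otimes_{\Q[M]}I_M$.

(1) Let $I$ be the augmentation ideal of $\Z[M]$. The derivation $d_k$ induces a $\Z[G]$-linear map
\[
\Z[G]\otimes_{\Z[M]}I\longrightarrow\Z_p[[\bS_k]]^r,
\]
which sends $w-1$ to $d_k(\varphi(w))\neq0$. The target is torsion-free over $\Z[G]$ by Lemma~\ref{lem:domain}. So $w-1$ is not a torsion element, and it is nonzero in the localisation $V$.

(2) Say that a word has \emph{depth} $i$ if it lies in $R_i\smallsetminus R_{i+1}$. Let $k_0\leqslant k$ be the depth of $[a,b]$. One of $a,b$, which we call $s$, lies outside $R_{k_0}$, since otherwise $[a,b]\in R_{k_0+1}$.

We claim that if $w$ has depth $i\geqslant k_0$, then $[w,sws^{-1}]$ has depth $i+1$. Put $\bR=\bF^{(i)}$. As $s$ is nontrivial in $\bS_i$, Lemma~\ref{lem:domain} shows that the images of $w$ and $sws^{-1}$ in $\bR/\bF^{(i+1)}$ are linearly independent over $\Z_p$. Their images therefore remain independent under some continuous homomorphism $\bR\to\Z_p^2$. Since $\bR$ is free pro-$p$, this lifts to a homomorphism to the Heisenberg group over $\Z_p$, and there the two elements do not commute. The Heisenberg group is metabelian, so the lift kills $\bF^{(i+2)}$. This proves the claim.

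It follows that $\langle a,b\rangle$ contains a word $w$ of depth exactly $k$. Let $V_0\leqslant V$ be the span of $a-1$ and $b-1$. It contains $g-1$ for every $g\in\langle a,b\rangle$. The natural map $V\to\D_G$ is nonzero on $V_0$, because $s\neq1$ in $G$. It kills $w-1$, which is a nonzero element of $V_0$ by (1). Hence $V_0$ has dimension two.
\end{proof}

Property (1) is enough to lift the RFRS condition through an extension.

\begin{lem}\label{lem:extension}
Let $K'\leqslant K$ be normal subgroups of $F$. Suppose that $G=F/K$ is RFRS, and that every $w\in K\smallsetminus K'$ is independent over $G$ modulo $K'$. Then $M=F/K'$ is RFRS.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:residual}, it suffices to show that each $w\in K\smallsetminus K'$ survives in a RFRS quotient of $M$. Let $(H_i)$ be a chain witnessing that $G$ is RFRS, and let $M_i$ be the preimage of $H_i$ in $M$. Choose a finite list $T_0$ in $K'$ for which the integer $r=\rk_G\partial T_0$ is maximal. Then $\rk_G\partial(T_0,w)=r+1$. By Theorem~\ref{thm:approx}, we can fix $i$ such that
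\[
\rk_{G/H_i}\partial(T_0,w)>r.
\]
On the other hand, Lemma~\ref{lem:upper} gives $\rk_{G/H_i}\partial T\leqslant r$ for every finite list $T$ in $K'$. So $\partial w$ does not lie in the submodule $U\leqslant\Q[G/H_i]^m$ generated by $\partial K'$.

Fox differentiation induces a homomorphism from $M_i$ to the $\Q$-vector space $\Q[G/H_i]^m/U$, and we have just seen that it does not kill $w$. Thus $w$ survives in $\overline M=M/N_i$, where $N_i$ is the kernel of $M_i\to\HH_1(M_i;\Q)$.

It remains to see that $\overline M$ is RFRS. For $l<i$, the map $M_l\to\HH_1(H_l;\Q)$ kills $N_i$, and its kernel lies in $M_{l+1}$. The group $A=M_i/N_i$ is free abelian of finite rank. So the images of $M_0,\dots,M_i$, followed by $2A,4A,\dots$, form the required chain.
\end{proof}

We can now prove the main result, in a form that includes Theorem~\ref{thm:A}.

\begin{thm}\label{thm:main}
Every $\fF$-limit group is RFRS, $2$-independent and finitely presented.
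\end{thm}

\begin{proof}
Let the group be $F/K_\infty$, defined by $\varphi_n\colon F\to\bF_n$ and $\omega$. Let ${}^*\N=\N^\N/\omega$, where $0\in\N$. This is a totally ordered set in which $j+1$ is the immediate successor of $j$. For $j=(j_n)\in{}^*\N$, put
\[
K_j=\{w\in F:\varphi_n(w)\in\bF_n^{(j_n)}\text{ for $\omega$-almost all }n\},\qquad G_j=F/K_j.
\]
The $K_j$ form a descending family of normal subgroups, with $K_0=F$ and with intersection $K_\infty$. Each $w\notin K_\infty$ lies in $K_j\smallsetminus K_{j+1}$ for a unique $j\in{}^*\N$, which we call its \emph{depth}.

As a marked group, $G_j$ is the $\omega$-limit of the residually finite groups $F/\varphi_n^{-1}(\bF_n^{(j_n)})$. Any finite list in $K_{j+1}$ is mapped into $\bF_n^{(j_n+1)}$ for $\omega$-almost all $n$. So Lemma~\ref{lem:solvable} and Theorem~\ref{thm:approx} give the following.
\begin{enumerate}
\item[(a)] Every $w\in K_j\smallsetminus K_{j+1}$ is independent over $G_j$ modulo $K_{j+1}$.
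\item[(b)] If $[a,b]\notin K_{j+1}$, then $a,b$ are independent over $G_j$ modulo $K_{j+1}$.
\end{enumerate}

Let $J$ be the set of $j\in{}^*\N$ such that $G_i$ is RFRS for all $i\leqslant j$. It is an initial segment containing $0$. By (a) and Lemma~\ref{lem:extension}, if $j\in J$ then $j+1\in J$. Put
\[
K=\bigcap_{j\in J}K_j\quad\text{and}\quad M=F/K.
\]
The group $M$ is RFRS by Lemma~\ref{lem:residual}.

We check that $M$ is $2$-independent. Suppose that $[a,b]\notin K$, and let $T$ be a finite list in $K$. For all sufficiently large $j\in J$, the commutator $[a,b]$ lies outside $K_{j+1}$, while $T$ lies in $K_{j+1}$. For these $j$, (b) gives
\[
\rk_{G_j}\partial(T,a,b)=\rk_{G_j}\partial T+2.
\]
The marked groups $G_j$ converge to $M$ as $j$ increases through $J$, so the same equality holds over $M$ by Theorem~\ref{thm:approx}. Thus $M$ is $2$-independent. By Theorem~\ref{thm:E}, it is finitely presented, and so $K$ is the normal closure of a finite set $W$.

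It remains to show that $K=K_\infty$. We have $K_\infty\leqslant K$. Suppose that $W\not\subseteq K_\infty$, and let $j_0$ be the least depth of an element of $W\smallsetminus K_\infty$. Then
\[
K\leqslant K_{j_0}\quad\text{and}\quad K\not\leqslant K_{j_0+1}.
\]
The second statement shows that $j_0+1\notin J$, and hence that $j_0\notin J$. Now take any $i\leqslant j_0$. If $i\in J$, then $G_i$ is RFRS. If not, then $i$ is larger than every element of $J$, so
\[
K_i\leqslant K\leqslant K_{j_0}\leqslant K_i,
\]
and $G_i=M$ is again RFRS. This shows that $j_0\in J$, a contradiction.
\end{proof}

We finish with the applications.

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Enumerate $S=\{s_1,s_2,\dots\}$, and suppose that no finite subset has the stated property. Then for each $n$ there is a homomorphism $\varphi_n\colon F\to\bF_n$, with $\bF_n\in\fF$, that kills $s_1,\dots,s_n$ but does not kill all of $S$. For any nonprincipal $\omega$, we have $S\subseteq K_\infty$. By Theorem~\ref{thm:main}, $K_\infty$ is the normal closure of a finite set. For $\omega$-almost all $n$, the map $\varphi_n$ kills this set, and therefore kills $S$. This is a contradiction.

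For the last assertion, write the coefficients as words in finitely many generators. Replace these generators by new variables, apply the first assertion, and substitute back.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $G$ be a nontrivial $\fF$-limit group with no $\Z^2$. By Theorems~\ref{thm:main} and~\ref{thm:E}, it has a free-by-cyclic subgroup $H$ of finite index. Linton proved that a finitely generated free-by-cyclic group is hyperbolic and locally quasiconvex if it contains no mapping torus of an injective endomorphism of a nontrivial finitely generated free group \cite[Corollary 1.2]{Lin25}.

Suppose that $L\leqslant H$ is such a mapping torus. Then $b_1^{(2)}(L)=0$ by \cite[Theorem 1.39]{Luc02}, so $\D_L\otimes_{\Q[L]}I_L$ has dimension one. Since $L$ is $2$-independent, it is abelian. It is also torsion-free and maps onto $\Z$ with nontrivial kernel, so it contains $\Z^2$. This is a contradiction, and therefore $H$ and $G$ are hyperbolic and locally quasiconvex.

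We saw in the proof of Theorem~\ref{thm:E} that $H$ is an HNN extension of a finitely generated free group along finitely generated subgroups. These subgroups are quasiconvex, so $H$ has a quasiconvex hierarchy. A hyperbolic group with such a hierarchy is virtually compact special \cite[Theorem 13.3]{Wis21}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $G$ be finitely generated and parafree. It is residually torsion-free nilpotent, so it embeds in its pro-$p$ completion. This completion is free pro-$p$, because $G$ has the same finite $p$-quotients as a free group of finite rank. Two-generator subgroups of $G$ are free \cite[Theorem 4.2]{Bau69}, so $G$ contains no $\Z^2$, and Theorems~\ref{thm:A} and~\ref{thm:C} apply.

A hyperbolic virtually compact special group is linear over $\Z$, and its quasiconvex subgroups are separable \cite{HW08}. By local quasiconvexity, this covers all finitely generated subgroups of $G$. Finally, the isomorphism problem is solvable for torsion-free hyperbolic groups \cite{DG08}.
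\end{proof}

\end{document}
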